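\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem*{theorem*}{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Wr}{W}

\title{A Counterexample to Wigderson's Conjecture\\ on Dimension Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

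\begin{document}
\maketitle

\begin{abstract}
In 2004 Wigderson conjectured that the generators of an expanding Cayley graph form a dimension expander in every irreducible representation of the group. Lubotzky and Zelmanov proved this in characteristic zero. We show that the conjecture is false over every field of positive characteristic $p$, even for solvable groups of order prime to $p$ and absolutely irreducible representations.

Our Cayley graphs have degree and spectral gap bounded by absolute constants. Yet their representations on $\F_p^N$ have a subspace of dimension at most $N^{1-c}$ that the generators expand by a factor of only $1+N^{-c}$, where $c=c(p)>0$. The subspace is a direct sum of Reed-Solomon codes. Expansion of the graphs comes from Weil's bound, together with a degree reduction based on wreath products.

We also show that Hermitian methods give more in characteristic zero than was known. Over such fields we construct explicit lossy two-source rank condensers, for $r$-dimensional subspaces of $\F^n$, with output length $O(r^2+nr^{1-\Omega(1)})$. This answers a question of Forbes and Guruswami in characteristic zero.
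\end{abstract}

\tableofcontents

\section{Introduction}

Linear-algebraic pseudorandomness studies objects that do for the dimension of a subspace what expanders and condensers do for the size of a set. Its central object is the \emph{dimension expander}, a constant number of linear maps that together increase the dimension of every small subspace by a constant factor. Dimension expanders are closely tied to rank condensers and subspace designs~\cite{FG}, and they give lower bounds for tensor rank~\cite{Dvir}.

The first proposal for constructing them was a conjecture of Wigderson~\cite{Wig}: take a group with an expanding Cayley graph, and let its generators act in any irreducible representation. Lubotzky and Zelmanov~\cite{LZ} proved that this works in characteristic zero. Their proof measures distances between orthogonal projections, which has no meaning over a finite field. Constructions for finite fields were later found by other means~\cite{BY,FG,GRX}. The conjecture itself was left open in positive characteristic; see Dvir and Wigderson~\cite[Conjecture 7.1]{DW} and Forbes and Guruswami~\cite[Section 7.1]{FG}.

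Our main result is that the conjecture fails in every positive characteristic $p$. It fails even in the most favorable case, when $p$ does not divide the order of the group. In that case the representations in characteristic $p$ are reductions of complex representations, with the same dimensions and the same decompositions into irreducibles. Thus reduction modulo $p$ preserves the absence of invariant subspaces, but can create subspaces that are almost invariant.

This shows that Hermitian arguments about rank are a separate resource, available only in characteristic zero. Our second result applies that resource to \emph{two-source rank condensers}, which are derandomized tensor products introduced in~\cite{FG}. Rank-metric codes give such condensers with output length $\Theta(nr)$, and Forbes and Guruswami asked whether a small loss in rank allows output length $o(nr)$. We obtain a polynomial saving in characteristic zero. The output length is optimal up to a constant when $r\ge n^{1-\Omega(1)}$, but is far from optimal for small $r$.

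\paragraph{Organization:} Sections~\ref{sec:dim} and~\ref{sec:two} give definitions, prior work, informal statements and the main ideas. After fixing notation (Section~\ref{sec:not}), we develop the degree reduction in Section~\ref{sec:wreath} and prove the main theorem in Section~\ref{sec:counter}. The condensers are constructed in Section~\ref{sec:two-constr}, which is independent of those two sections. Appendix~\ref{sec:exist} contains the one probabilistic argument we need.

\section{Dimension Expanders}\label{sec:dim}

We start with the definition, which is due to Barak, Impagliazzo, Shpilka and Wigderson~\cite{BISW}.

\begin{definition}
Let $\F$ be a field, $\eps>0$ and $\alpha\ge1$. Matrices $A_1,\ldots,A_d\in\F^{N\times N}$ form an \textbf{$(\eps,\alpha)$-dimension expander} if $\dim\sum_iA_i(V)\ge\alpha\dim V$ for every subspace $V\subseteq\F^N$ with $\dim V\le\eps N$.
\end{definition}

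Let $G$ be a finite group and let $S\subseteq G$ be \emph{symmetric}, by which we mean that it is closed under inversion and contains the identity. The \emph{spectral gap} of $(G,S)$ is one minus the second largest eigenvalue of the random walk on the Cayley graph. We state the conjecture in a weak form, where the constants may depend on everything except the group and its representation.

\begin{conjecture}[Wigderson~\cite{Wig}]\label{conj}
For every field $\F$, every $d$ and every $\gamma>0$ there are $\eps>0$ and $\alpha>1$ such that the following holds. If $|S|\le d$, if $(G,S)$ has spectral gap at least $\gamma$, and if $\rho:G\to\GL_N(\F)$ is irreducible, then $\rho(S)$ is an $(\eps,\alpha)$-dimension expander.
\end{conjecture}

Over $\C$ this is the theorem of Lubotzky and Zelmanov~\cite{LZ}, which also follows from Harrow's work on quantum expanders~\cite{Harrow}.

When the characteristic divides $|G|$, one should not expect the statement to hold. For example, $\SL_3(\F_p[x])$ has property $T$. It acts irreducibly on $(\F_p[x]/(P))^3$ for an irreducible polynomial $P$, and it nearly preserves the vectors of low degree. Examples of this kind are generated by unipotent matrices. A group of order prime to $p$ contains no unipotent matrix other than the identity, and this coprime case is the substance of the question.

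\smallskip\noindent\textbf{Our Work.} We give a counterexample in the coprime case.

\begin{theorem*}[Main Theorem, informal version of Theorem~\ref{thm:main}]
For every prime $p$ there are constant-degree expanding Cayley graphs of solvable groups of order prime to $p$, with absolutely irreducible representations on $\F_p^N$, in which some subspace of dimension $N^{1-\Omega(1)}$ expands by a factor of only $1+N^{-\Omega(1)}$. Hence Conjecture~\ref{conj} is false over every field of positive characteristic.
\end{theorem*}

The construction has two steps. The first gives an example of \emph{unbounded} degree. Let $\Omega\subseteq\F_q$ have size much smaller than $\sqrt q$, and consider the group of nowhere-zero functions $\Omega\to\F_q$, acting on $\F_q^\Omega$ by multiplication. Its order is prime to $p$. By Weil's bound, the linear polynomials $\alpha-x$ with $\alpha\notin\Omega$ form an expanding generating set, as in the Cayley graphs of Chung~\cite{Chung}. However, multiplication by a linear polynomial raises degrees by one. So these generators barely move the Reed-Solomon code of polynomials of degree less than $r$. If $\Omega$ is a multiplicative subgroup, we can make the representation irreducible by adding the substitutions $x\mapsto\omega x$ for $\omega\in\Omega$, and these preserve the code exactly.

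The second step reduces the degree to a constant. We take many copies of the representation, permuted by an expanding group $K$, and let a \emph{single} generator multiply different copies by different linear polynomials. This generator still raises degrees by one. Its conjugates under $K$ bring each linear polynomial to each copy, so it can stand in for the whole generating set. The danger is that a character depending on many copies might see their contributions cancel. We prevent this by first building a subgroup that acts on the copies independently. The average of a character then factors over the copies, and it suffices to bound one factor.

\section{Two-Source Rank Condensers}\label{sec:two}

We use the balanced, bilinear form of the definition of Forbes and Guruswami~\cite{FG}.

\begin{definition}
A bilinear map $B:\F^n\times\F^n\to\F^t$ is an \textbf{$(r,r,\eps)$-two-source rank condenser} if $B(V\times W)$ spans a space of dimension at least $(1-\eps)r^2$ for all $r$-dimensional $V,W\subseteq\F^n$. It is \textbf{explicit} if its coefficients can be computed in time $\mathrm{poly}(n)$.
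\end{definition}

It is shown in~\cite{FG} that for $\eps=0$ these objects are equivalent to rank-metric codes, so that the optimal output length is $\Theta(nr)$. For constant $\eps>0$ a random map achieves $t=O(n/r+r^2)$, and~\cite{FG} match this for constant $r$ using exhaustive search. Their third open question asks for $t=o(nr)$ with $r$ growing. Recent work on rank condensers~\cite{GRSZ,CDG} concerns the seeded, single-source problem.

\begin{theorem*}[Informal version of Theorem~\ref{thm:two}]
In characteristic zero, for every constant $\eps>0$, there are explicit $(r,r,\eps)$-two-source rank condensers with $t=O(r^2+nr^{1-\Omega(1)})$.
\end{theorem*}

We encode both sources and multiply selected pairs of coordinates, one pair for each edge of a bipartite graph. The coordinates restrict to vectors $u_x\in V^*$ and $w_y\in W^*$, and we need the tensors $u_x\otimes w_y$ on the edges to have large rank. After a change of inner product, each $u_x$ is correlated with few other $u_{x'}$, and likewise for the $w_y$. The correlations are therefore a mixture of a few matchings. The tensors can be strongly correlated only if some pair of these matchings is an approximate automorphism of the graph. A non-malleable extractor supplies a graph with no approximate automorphisms.

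\section{Notation}\label{sec:not}

We write $[N]=\{0,\ldots,N-1\}$, and $\Z_m$ for the cyclic group of order $m$. Expectations are over uniform distributions. A \emph{character} of a finite abelian group is a homomorphism to $\C^*$. For finite groups $Q$ and $K$, the \emph{wreath product} $Q\wr K$ is $Q^K\rtimes K$, where $K$ permutes coordinates by $(g\cdot u)_j=u_{g^{-1}j}$. A representation of $Q$ on a space $Y$ gives a representation of $Q\wr K$ on $Y^K$.

\section{Constructions of Expanding Wreath Products}\label{sec:wreath}

In this section we show how to extend an expanding wreath product by an abelian layer, at the cost of one new generator whose coordinates we control. We first recall the tools we build on.

\subsection{Previous Constructions}

We measure expansion by the following quantity, which is within a constant factor of the reciprocal of the Kazhdan constant.

\begin{definition}
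For a finite group $G$ and $S\subseteq G$, let $\kappa(G,S)$ be the least $\kappa\le\infty$ such that
\[
\max_{g\in G}\|gv-v\|\le\kappa\cdot\max_{s\in S}\|sv-v\|
\]
for every vector $v$ in every unitary representation of $G$.
\end{definition}

\begin{lemma}\label{lem:gap}
If $S$ is symmetric and $\kappa(G,S)\le\kappa$, then $(G,S)$ has spectral gap at least $1/(\kappa^2|S|)$.
\end{lemma}
\begin{proof}
Let $v\in\C^G$ be a unit vector orthogonal to the constants. Then $\E_g\|gv-v\|^2=2$, so some $s\in S$ has $\|sv-v\|^2\ge2/\kappa^2$. Hence $1-\E_s\langle sv,v\rangle=\frac12\E_s\|sv-v\|^2\ge1/(\kappa^2|S|)$.
\end{proof}

Alon, Lubotzky and Wigderson~\cite{ALW} showed that a semidirect product expands when a few \emph{orbits} expand in its normal subgroup. We use the following version.

\begin{lemma}[Alon, Lubotzky and Wigderson~\cite{ALW}]\label{lem:alw}
Let a finite group $H$ act on a finite abelian group $A$, and let $T\subseteq H$ have $\kappa(H,T)\le\kappa$. Let $F$ be a list of elements of $A$ such that
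\[
\E_{h\in H,\,f\in F}|\chi(hfh^{-1})-1|^2\ge\delta
\]
for every nontrivial character $\chi$ of $A$. Then $\kappa(A\rtimes H,T\cup F)\le\kappa+2(2\kappa+1)/\sqrt\delta$.
\end{lemma}
\begin{proof}
Suppose that each element of $T\cup F$ moves $v$ by at most $\eta$. Then each $h\in H$ moves $v$ by at most $\kappa\eta$, so each $hfh^{-1}$ moves it by at most $(2\kappa+1)\eta$. Decompose $v=\sum_\chi v_\chi$ into eigenvectors of $A$, where $v_1$ is the fixed component. Then
\[
\delta\|v-v_1\|^2\le\sum_\chi\E_{h,f}|\chi(hfh^{-1})-1|^2\,\|v_\chi\|^2=\E_{h,f}\|hfh^{-1}v-v\|^2\le(2\kappa+1)^2\eta^2\;.
\]
Every $a\in A$ moves $v$ by at most $2\|v-v_1\|$. As every element of $A\rtimes H$ has the form $ah$, the claim follows.
\end{proof}

Our starting point is a family of expanding wreath products with a small cyclic base. This is an instance of the expanders in group algebras of Meshulam and Wigderson~\cite{MW}. We prove it in Appendix~\ref{sec:exist}.

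\begin{proposition}\label{prop:base}
There are absolute constants $d_0,\kappa_0$ such that the following holds. Let $m\in\{2,3\}$, $\tau\in\{5,7\}$ and $M\ge1$. Then there are a group $K$, whose order is a power of $\tau$ with $M\le|K|\le\tau^8M$, and a set $T\subseteq\Z_m\wr K$ with $|T|\le d_0$ and $\kappa(\Z_m\wr K,T)\le\kappa_0$.
\end{proposition}

\subsection{Adding an Abelian Layer}

The generators in Proposition~\ref{prop:base} are random, and a random multiplier would not come close to preserving a Reed-Solomon code. For the later layers we instead write a prescribed generating set into the coordinates of one element. Rozenman, Shalev and Wigderson~\cite{RSW} used this device for wreath products of alternating groups. Our groups are solvable and $K$ only acts regularly, so we need a different analysis.

A list $\Sigma$ of elements of a finite abelian group is \emph{$\beta$-biased} if $|\E_{a\in\Sigma}\chi(a)|\le\beta$ for every nontrivial character $\chi$.

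\begin{proposition}\label{prop:layer}
Let a finite group $Q$ act on a finite abelian group $A$, fixing no nontrivial character of $A$. Let $\Sigma$ be a $\frac12$-biased list in $A$, and let $K$ be a finite group with $|K|\ge4|\Sigma|$. Suppose that $\kappa(Q\wr K,T)\le\kappa$. Then there is an $f\in A^K$, all of whose coordinates lie in $\Sigma$, such that
\[
\kappa\bigl((A\rtimes Q)\wr K,\;T\cup\{f\}\bigr)\le13\kappa+6\;.
\]
\end{proposition}
\begin{proof}
Fill the coordinates of $f$ by repeating the list $\Sigma$. The last, incomplete repetition occupies at most a quarter of the coordinates, so the list $(f_g)_{g\in K}$ is $\frac34$-biased.

We apply Lemma~\ref{lem:alw} to $(A\rtimes Q)\wr K=A^K\rtimes(Q\wr K)$. Let $\chi=(\chi_j)_{j\in K}$ be a nontrivial character of $A^K$, and let $\psi=\chi_{j_0}$ be a nontrivial component. Write $h\in Q\wr K$ as $h=ug$ with $u\in Q^K$ and $g\in K$. The $j$-th coordinate of $hfh^{-1}$ is $u_j\cdot f_{g^{-1}j}$. For uniform $h$, the elements $u_j$ and $g$ are independent and uniform. Therefore
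\[
\Bigl|\E_h\chi(hfh^{-1})\Bigr|\le\E_{g\in K}\prod_{j\in K}\Bigl|\E_{w\in Q}\chi_j(w\cdot f_{g^{-1}j})\Bigr|\le\E_{g\in K}\Bigl|\E_{w\in Q}\psi(w\cdot f_g)\Bigr|\;,
\]
where we kept only the factor $j_0$ and used that $g^{-1}j_0$ is uniform.

Put $\psi^w(a)=\psi(w\cdot a)$. By Cauchy-Schwarz, the square of the right-hand side is at most
\[
\E_{w,w'\in Q}\ \E_{g\in K}\ \bigl(\psi^w\overline{\psi^{w'}}\bigr)(f_g)\;.
\]
The orbit of $\psi$ has at least two elements, so $\psi^w\ne\psi^{w'}$ with probability at least $\frac12$. In that case the inner average has absolute value at most $\frac34$. Thus the whole expression is at most $\frac78$, and
\[
\E_h|\chi(hfh^{-1})-1|^2\ge2-2\sqrt{7/8}\ge\tfrac18\;.
\]
Lemma~\ref{lem:alw} with $\delta=\frac18$ gives the result, as $2\sqrt8\le6$.
\end{proof}

\section{Construction of the Counterexample}\label{sec:counter}

We now carry out the plan of Section~\ref{sec:dim}. To obtain a representation that is absolutely irreducible over the prime field, we also let the Galois group of $\F_q$ act.

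\subsection{The Example of Unbounded Degree}

\begin{construction}\label{con:ring}
Let $p$ be a prime, and let $b$ be the least prime not dividing $6p(p-1)$. Let $e>1$ be an integer coprime to $6p(p-1)$, and set
\[
k=be,\qquad q=p^k,\qquad \ell=\frac{p^e-1}{p-1}\;.
\]
Let $U\subseteq\F_q^*$ be the subgroup of $(p-1)$-th powers, and let $\Omega\subseteq U$ be the subgroup of order $\ell$. Define
\[
R=\F_q[x]/(x^\ell-1)\cong\F_q^\Omega\;,
\]
where the isomorphism is evaluation on $\Omega$. The following three groups act $\F_p$-linearly on $R$.
\begin{itemize}
\item The group $\Phi=\langle\varphi\rangle$ of order $k$, where $\varphi(\sum_jf_jx^j)=\sum_jf_j^px^j$.
\item The group $\Omega$, where $\omega$ sends $f(x)$ to $f(\omega x)$.
\item The group $A=\{a\in R: a(y)\in U\text{ for all }y\in\Omega\}\cong U^\Omega$, by multiplication.
\end{itemize}
\end{construction}

The first two groups act by ring automorphisms, and $\varphi\omega\varphi^{-1}=\omega^p$. Both preserve $A$; for $\varphi$ this follows from the identity $(\varphi a)(y^p)=a(y)^p$. Since $|U|=(q-1)/(p-1)\equiv k\pmod{p-1}$, our choice of $k$ gives
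\begin{equation}\label{eq:coprime}
\gcd(|U|,p-1)=1,\qquad\text{and hence}\qquad\F_q^*=U\times\F_p^*\;.
\end{equation}

We use the following form of Weil's bound.

\begin{theorem}[Weil; see {\cite[Theorem 5.41]{LN}}]\label{thm:weil}
Let $\psi$ be a character of $\F_q^*$ of order $D>1$, extended by $\psi(0)=0$. Let $P\in\F_q[z]$ be monic, not a $D$-th power, and with at most $\ell$ distinct roots in $\overline{\F}_q$. Then $|\sum_{\alpha\in\F_q}\psi(P(\alpha))|\le(\ell-1)\sqrt q$.
\end{theorem}

\begin{lemma}\label{lem:bias}
Assume the setup of Construction~\ref{con:ring}. The list $\Sigma=\bigl((\alpha-x)^{p-1}\bigr)_{\alpha\in\F_q\setminus\Omega}$ is $\frac12$-biased in $A$.
\end{lemma}
\begin{proof}
Let $\chi$ be a nontrivial character of $A$, and let $\psi$ be a character of $\F_q^*$ of order $q-1$. Raising to the power $p-1$ maps $(\F_q^*)^\Omega$ onto $A$, so its composition with $\chi$ is nontrivial. This composition has the form $(z_y)_y\mapsto\prod_y\psi(z_y)^{n_y}$, with exponents $0\le n_y<q-1$ that are not all zero. Thus
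\[
\chi\bigl((\alpha-x)^{p-1}\bigr)=\psi(P(\alpha)),\qquad\text{where}\quad P(z)=\prod_{y\in\Omega}(z-y)^{n_y}\;.
\]
The polynomial $P$ is not a $(q-1)$-th power. Applying Theorem~\ref{thm:weil} and removing the $\ell$ terms with $\alpha\in\Omega$, we find that the bias is at most $((\ell-1)\sqrt q+\ell)/(q-\ell)$. As $b,e\ge5$, we have $\ell\le q^{1/5}$ and $q\ge2^{25}$, so this is less than $\frac12$.
\end{proof}

\subsection{Reducing the Degree}

We would like to add the layers $\Phi$, $\Omega$ and $A$ in turn using Proposition~\ref{prop:layer}. For the first of these we need a group that moves all nontrivial characters. We obtain one by taking $m$ copies of $R$ and requiring the $m$ Galois automorphisms to have product one.

\begin{construction}\label{con:group}
Assume the setup of Construction~\ref{con:ring}. Choose $m\in\{2,3\}$ and $\tau\in\{5,7\}$, both different from $p$. Let $C=\{(c_1,\ldots,c_m)\in\Phi^m:c_1\cdots c_m=1\}$, and define
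\[
Q_0=\Z_m,\qquad Q_1=C\rtimes Q_0,\qquad Q_2=\Omega^m\rtimes Q_1,\qquad Q_3=A^m\rtimes Q_2\;.
\]
These groups act on $R^m$, with $\Z_m$ shifting the coordinates cyclically and the other factors acting coordinate-wise. Let $K$ be the group given by Proposition~\ref{prop:base} for $M=4q^3$. Define $G=Q_3\wr K$, and let $\rho$ be its representation on the $\F_p$-space
\[
Y=(R^m)^K,\qquad N=\dim_{\F_p}Y=k\ell m|K|\;.
\]
\end{construction}

\begin{lemma}\label{lem:nofix}
Assume the setup of Construction~\ref{con:group}. The groups $Q_0$, $Q_1$ and $Q_2$ fix no nontrivial character of $C$, $\Omega^m$ and $A^m$ respectively.
\end{lemma}
\begin{proof}
The product of the $m$ cyclic shifts of an element of $C$ is the identity. So a character of $C$ fixed by $Q_0$ satisfies $\chi^m=1$. It is trivial since $\gcd(m,k)=1$.

For the other two claims, note that for each $i$ the group $C$ has an element whose $i$-th coordinate is $\varphi$. Hence each component $\chi_i$ of a fixed character of $\Omega^m$ satisfies $\chi_i^p=\chi_i$, and is trivial by~\eqref{eq:coprime}.

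Each component $\chi_i$ of a fixed character of $A^m$ is fixed by $\Omega$ and by $\varphi$. The first condition gives $\chi_i(a)=\prod_y\psi(a(y))$ for a single character $\psi$ of $U$. Then $\chi_i(\varphi a)=\chi_i(a)^p$, so again $\chi_i^p=\chi_i$ and $\chi_i$ is trivial.
\end{proof}

\begin{lemma}\label{lem:irr}
Assume the setup of Construction~\ref{con:group}. The representation $\rho$ is absolutely irreducible.
\end{lemma}
\begin{proof}
The ring $Y$ is a product of copies of $\F_q$. Thus $Y\otimes\overline{\F}_p\cong\overline{\F}_p^{\,X}$ as algebras, where $X$ is the set of ring homomorphisms $Y\to\overline{\F}_p$.

We claim that the group of units $(A^m)^K$ spans $Y$ over $\F_p$. The difference of two of its elements that disagree in exactly one copy of $\F_q$ is a nonzero element supported on that copy. The multiples of this element by $U$ span the copy, by~\eqref{eq:coprime}. This proves the claim. It follows that an invariant subspace of $Y\otimes\overline{\F}_p$ is an ideal, and so is spanned by the coordinates in some subset of $X$.

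The subgroup $Q_2\wr K$ acts by ring automorphisms, and it remains to see that it is transitive on $X$. An element of $X$ selects one copy of $R$ and maps $\sum_jf_jx^j\mapsto\sum_j\sigma(f_j)y^j$, for some $\sigma\in\mathrm{Gal}(\F_q/\F_p)$ and $y\in\Omega$. The groups $K$ and $\Z_m$ move the selected copy to any other. The group $C$ then changes $\sigma$ arbitrarily. Finally, $\omega\in\Omega$ keeps $\sigma$ and replaces $y$ by $\sigma(\omega)y$, which can be any element of $\Omega$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
There are absolute constants $d$ and $\gamma>0$ such that for every prime $p$ there is a $c>0$ with the following property. For infinitely many $N$ there are a finite group $G$, a symmetric set $S\subseteq G$, a representation $\rho:G\to\GL_N(\F_p)$ and a nonzero subspace $V\subseteq\F_p^N$ such that
\begin{enumerate}
\item $G$ is solvable, and $p$ does not divide $|G|$;
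\item $|S|\le d$, and $(G,S)$ has spectral gap at least $\gamma$;
\item $\rho$ is absolutely irreducible;
\item $\dim V\le N^{1-c}$ and $\dim\sum_{s\in S}\rho(s)V\le(1+N^{-c})\dim V$.
\end{enumerate}
In particular, Conjecture~\ref{conj} is false over every field of characteristic $p$.
\end{theorem}
\begin{proof}
Take $G$ and $\rho$ from Construction~\ref{con:group}, with $e$ sufficiently large in terms of $p$. The group $K$ has prime power order and $Q_3$ is built from abelian layers, so $G$ is solvable. Every prime factor of $|G|$ divides $m\tau k(q-1)$, which is prime to $p$. This gives (1), and (3) is Lemma~\ref{lem:irr}.

\underline{The Cayley graph expands:} Begin with the set $T\subseteq Q_0\wr K$ from Proposition~\ref{prop:base}. Apply Proposition~\ref{prop:layer} three times, to add the layers $C$, $\Omega^m$ and $A^m$. The hypothesis on characters is Lemma~\ref{lem:nofix}. For $C$ and $\Omega^m$ we use the list of all group elements. For $A^m$ we use $\Sigma^m$, which is $\frac12$-biased by Lemma~\ref{lem:bias}, because the average of a character over a product of lists is the product of the averages. Each of these lists has length at most $q^3\le|K|/4$.

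We obtain three elements $f_1,f_2,f_3$ such that $\kappa(G,T\cup\{f_1,f_2,f_3\})$ is bounded by an absolute constant. Let $S$ consist of $T\cup\{f_1,f_2,f_3\}$, the inverses of these elements, and the identity. Then $|S|\le2d_0+7$, and Lemma~\ref{lem:gap} gives (2).

\underline{The representation does not expand:} For $r\le\ell$, let $V_r\subseteq Y$ consist of the elements that are represented, in every copy of $R$, by a polynomial of degree less than $r$. Then $\dim V_r=rN/\ell$. All elements of $S$ other than $f_3^{\pm1}$ lie in $Q_2\wr K$, which preserves $V_r$. The element $f_3$ multiplies each copy of $R$ by a polynomial of degree $p-1$. So for $r+p-1\le\ell$,
\[
V_r+\rho(f_3)V_r\subseteq V_{r+p-1}\;.
\]
Applying $\rho(f_3)^{-1}$ shows that $V_r+\rho(f_3)^{-1}V_r$ has the same dimension as the left-hand side. Therefore
\[
\dim\sum_{s\in S}\rho(s)V_r\le\Bigl(1+\frac{2(p-1)}{r}\Bigr)\dim V_r\;.
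\]
Since $|K|\le4\cdot7^8q^3$ and $\ell\le q^{1/5}$, we have $N\le q^4$ for large $e$. Hence $\ell\ge p^{e/2}=q^{1/(2b)}\ge N^{1/(8b)}$. Taking $V=V_r$ with $r=\lceil\sqrt\ell\,\rceil$ gives (4) with $c=1/(17b)$.

Finally, (3) and (4) are preserved when $\F_p$ is extended to any field of characteristic $p$.
\end{proof}

As $p$ does not divide $|G|$, the representation $\rho$ is the reduction of an irreducible complex representation of the same dimension. By~\cite{LZ}, the same set $S$ is a $(\frac12,1+\Omega(1))$-dimension expander in that representation. The expansion is thus lost in the reduction modulo $p$.

\section{Constructions of Two-Source Rank Condensers}\label{sec:two-constr}

In this section we prove the second result. We first obtain graphs without approximate automorphisms, then use them as inner condensers, and finally compose with the folded Wronskian as in~\cite{FG}.

\subsection{Non-Malleable Graphs}

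Two-source non-malleable extractors were defined by Cheraghchi and Guruswami~\cite{CG}. We need only the case of uniform sources in Li's construction.

\begin{theorem}[Li~\cite{Li}]\label{thm:li}
There is a constant $0<\beta\le1$ such that, for every large power of two $N$, there is a polynomial-time computable function $\Ext:[N]^2\to\{0,1\}^{\lfloor\beta\log_2N\rfloor}$ with the following property. Let $X,Y\in[N]$ be independent and uniform, and let $f,g:[N]\to[N]$ be functions, at least one of which has no fixed point. Then $(\Ext(X,Y),\Ext(f(X),g(Y)))$ is within statistical distance $N^{-\beta}$ of $(Z,\Ext(f(X),g(Y)))$, where $Z$ is uniform and independent of $X,Y$.
\end{theorem}

Call an injective partial map on $[N]$ a \emph{matching} if it has no fixed point.

\begin{definition}
A set $E\subseteq[N]^2$ is \textbf{$(\pi,\eta)$-non-malleable} if $\bigl||E|-\pi N^2\bigr|\le\eta\pi N^2$, and
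\[
|\{(x,y)\in E:(f(x),g(y))\in E\}|\le(1+\eta)\pi|E|
\]
whenever each of $f,g$ is a matching or the identity, and they are not both the identity.
\end{definition}

\begin{corollary}\label{cor:nm}
Let $N$ be a large power of two, let $\eta\le\frac12$, and let $\pi=2^{-j}\le1$ satisfy $N^{-\beta}\le\eta\pi^2/6$. Then there is an explicit $(\pi,\eta)$-non-malleable set $E\subseteq[N]^2$.
\end{corollary}
\begin{proof}
The hypothesis implies $j\le\beta\log_2N$. Let $E$ be the set on which the first $j$ bits of $\Ext$ vanish. Its density is within $N^{-\beta}$ of $\pi$, which gives the first condition.

A matching extends to a permutation with at most one fixed point: close each path into a cycle, and put the untouched points in one further cycle. Redirecting that fixed point, if there is one, gives a function $f$ with no fixed point for which $f(X)$ is $1/N$-close to uniform. By Theorem~\ref{thm:li}, the pairs we must count have density at most
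\[
\pi\bigl(|E|/N^2+2/N\bigr)+N^{-\beta}\le\pi|E|/N^2+3N^{-\beta}\le(1+\eta)\pi|E|/N^2\;.\qedhere
\]
\end{proof}

\subsection{The Inner Condenser}

We rescale vectors and then bound their rank by a second moment, as in the work of Barak, Dvir, Wigderson and Yehudayoff~\cite{BDWY} on design matrices. The rescaling is due to Barthe~\cite{Barthe} and Forster~\cite{Forster}. We include a proof of the version we need.

\begin{lemma}\label{lem:forster}
Let $(u_x)_{x\in I}$ be vectors in $\C^r$ that can be partitioned into $D$ linearly independent sets, and let $\eta>0$. After an invertible linear map and a nonzero rescaling of each vector, the $u_x$ are unit vectors with $\sum_{x'\in I}|\langle u_x,u_{x'}\rangle|^2\le(1+\eta)D$ for all $x\in I$.
\end{lemma}
\begin{proof}
By adding vectors, we may assume that each of the $D$ sets is a basis. For real $z=(z_x)_x$ put
\[
P(z)=\sum_xe^{z_x}u_xu_x^*,\qquad F(z)=\log\det P(z)-\frac1D\sum_xz_x\;.
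\]
For each of the $D$ bases $I_0$, the Cauchy-Binet formula gives $\log\det P(z)\ge\sum_{x\in I_0}z_x-O(1)$. Averaging shows that $F$ is bounded below, so its gradient takes arbitrarily small values.

Let $v_x=e^{z_x/2}P(z)^{-1/2}u_x$. Then $\sum_xv_xv_x^*$ is the identity, and $\partial F/\partial z_x=\|v_x\|^2-1/D$. Choose $z$ so that $\|v_x\|^2\ge1/((1+\eta)D)$ for all $x$. The vectors $v_x/\|v_x\|$ are as required.
\end{proof}

\begin{proposition}\label{prop:inner}
Let $\eta\le\frac1{18}$, and let $E\subseteq[N]^2$ be $(\pi,\eta)$-non-malleable, with $\lambda:=\pi(N/r)^2\ge1/\eta$ and $|E|\ge N/\eta$. Let $u_x,w_y\in\C^r$ for $x,y\in[N]$. Suppose there are sets $I,I'\subseteq[N]$ of size at least $(1-\eta)N$ such that each of $(u_x)_{x\in I}$ and $(w_y)_{y\in I'}$ can be partitioned into $D\le N/r$ linearly independent sets. Then the tensors $u_x\otimes w_y$ with $(x,y)\in E$ span a space of dimension at least $(1-18\eta)r^2$.
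\end{proposition}
\begin{proof}
We first show that $E'=E\cap(I\times I')$ contains most of $E$. Let $\mu=|E|/N$ be the average degree. Apply non-malleability with $f$ the identity and $g$ each nonzero cyclic shift. This gives
\[
\sum_x\deg(x)^2\le|E|+N(1+\eta)\pi|E|\le N\mu^2\Bigl(\eta+\frac{1+\eta}{1-\eta}\Bigr)\le(1+4\eta)N\mu^2\;.
\]
Thus $\sum_x(\deg(x)-\mu)^2\le4\eta N\mu^2$. By Cauchy-Schwarz, the vertices outside $I$ meet at most $\eta N\mu+2\eta N\mu=3\eta|E|$ edges. The same holds for $I'$, so $|E'|\ge(1-6\eta)|E|$.

Now apply Lemma~\ref{lem:forster} to both families, which does not change the dimension of the span. Put $\Delta=(1+\eta)D$. The matrix $a(x,x')=|\langle u_x,u_{x'}\rangle|^2$ on $I\times I$ is symmetric, with unit diagonal and row sums at most $\Delta$. By the Birkhoff-von Neumann theorem for substochastic matrices, its off-diagonal part is $\Delta-1$ times a convex combination of matrices of matchings. The same holds for $a'(y,y')=|\langle w_y,w_{y'}\rangle|^2$.

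Let $\Gamma$ be the Gram matrix of the unit vectors $u_x\otimes w_y$ with $(x,y)\in E'$. We expand $a$ and $a'$ as above, and apply non-malleability to every term other than the pair of identities. This gives
\[
\operatorname{tr}\Gamma^2=\sum_{(x,y),(x',y')\in E'}a(x,x')\,a'(y,y')\le|E|+\Delta^2(1+\eta)\pi|E|\le(1+5\eta)\lambda|E|\;.
\]
Since $\operatorname{tr}\Gamma=|E'|$ and $|E|\ge(1-\eta)\lambda r^2$, we conclude that
\[
\operatorname{rank}\Gamma\ge\frac{(\operatorname{tr}\Gamma)^2}{\operatorname{tr}\Gamma^2}\ge\frac{(1-6\eta)^2(1-\eta)}{1+5\eta}\,r^2\ge(1-18\eta)r^2\;.\qedhere
\]
\end{proof}

\subsection{Composing with the Folded Wronskian}

Identify $\C^n$ with the polynomials of degree less than $n$. The folded Wronskian is the map $\Wr_r(\alpha):f\mapsto(f(\alpha),f(2\alpha),\ldots,f(2^{r-1}\alpha))$.

\begin{theorem}[Guruswami and Kopparty~\cite{GK}, in the form given in~\cite{FG}]\label{thm:gk}
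Let $1\le r'\le r\le n$, and let $V'\subseteq\C^n$ have dimension $r'$. Then
\[
\sum_{i\ge0}\bigl(r'-\dim\Wr_r(2^{ri})V'\bigr)\le\frac{r'(n-r')}{r-r'+1}\;.
\]
\end{theorem}

\begin{theorem}\label{thm:two}
There is an absolute constant $c>0$ such that the following holds for every constant $\eps\in(0,1)$ and all $n\ge r\ge1$. There is an explicit bilinear map with integer coefficients that is an $(r,r,\eps)$-two-source rank condenser over every field of characteristic zero, with output length $t=O_\eps(r^2+nr^{1-c})$.
\end{theorem}
\begin{proof}
Any two subspaces are defined over a finitely generated field, which embeds in $\C$. So it suffices to work over $\C$. We may assume that $r$ is large in terms of $\eps$, since otherwise we can use the lossless condenser of~\cite{FG}, which has $t=O(nr)$.

Put $\eta=\eps/18$ and $c=\beta/5$. Choose powers of two $N$ and $\pi$ with
\[
r^{1+c}\le N<2r^{1+c},\qquad 1/\eta\le\pi(N/r)^2<2/\eta\;.
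\]
For large $r$ we have $N^{-2c}\le\pi\le1$, and hence $N^{-\beta}\le\eta\pi^2/6$. Corollary~\ref{cor:nm} gives a $(\pi,\eta)$-non-malleable set $E$ with $N/\eta\le|E|\le O(r^2/\eta)$. Let $D=\lfloor N/r\rfloor$ and $J=\lceil64n/(\eta^2Dr)\rceil$, and define
\[
B(f,g)=\Bigl(f(2^{jDr+x})\cdot g(2^{jDr+y})\Bigr)_{j\in[J],\ (x,y)\in E}\;.
\]
This map is explicit, and its output length is $J|E|=O(r^2/\eps+nr^{1-c}/\eps^3)$.

Let $V,W$ have dimension $r$. Applying Theorem~\ref{thm:gk} to a subspace of $V$ of dimension $r-\lfloor\eta r/8\rfloor$ gives
\[
\sum_{i\in[JD]}\bigl(r-\dim\Wr_r(2^{ri})V\bigr)\le\frac{\eta JDr}{8}+\frac{8n}{\eta}\le\frac{\eta JDr}{4}\;,
\]
and likewise for $W$. Hence for some $j\in[J]$, the terms with $jD\le i<(j+1)D$ in the two sums total at most $\eta N/2$. Fix this $j$. Let $u_x\in V^*$ and $w_x\in W^*$ be evaluation at $2^{jDr+x}$, for $x\in[N]$.

Split $[Dr]$ into $D$ intervals of length $r$. In each interval choose a maximal independent subset of the $u_x$, and let $I$ be the union of these subsets. Then $I$ omits at most $\eta N/2+r\le\eta N$ elements of $[N]$. Define $I'$ in the same way for the $w_y$. By Proposition~\ref{prop:inner}, the coordinates of $B$ with index $j$ span a subspace of $V^*\otimes W^*$ of dimension at least $(1-\eps)r^2$. So the linear map $V\otimes W\to\C^t$ induced by $B$ has at least this rank.
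\end{proof}

\section{Open Questions}

Several problems remain.

\begin{enumerate}
\item Does Conjecture~\ref{conj} hold for finite simple groups whose order is prime to the characteristic? Our examples depend on large abelian normal subgroups.
\item Can the groups in Theorem~\ref{thm:main} be taken to be quotients of a single group with property $T$, with $S$ the image of a fixed generating set?
\item Can the output length in Theorem~\ref{thm:two} be reduced to $O(n/r+r^2)$? Our exponent $c$ is inherited from Theorem~\ref{thm:li} and is small.
\item Does Theorem~\ref{thm:two} hold over finite fields? Theorem~\ref{thm:main} shows that Hermitian proofs of such statements need not transfer.
\end{enumerate}

\begin{thebibliography}{BDWY11}
\small
\bibitem[ALW01]{ALW} N.~Alon, A.~Lubotzky and A.~Wigderson. Semi-direct product in groups and zig-zag product in graphs: connections and applications. \emph{FOCS}, 2001.
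\bibitem[Bar98]{Barthe} F.~Barthe. On a reverse form of the Brascamp-Lieb inequality. \emph{Invent. Math.} 134, 1998.
\bibitem[BDWY11]{BDWY} B.~Barak, Z.~Dvir, A.~Wigderson and A.~Yehudayoff. Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes. \emph{STOC}, 2011.
\bibitem[BISW04]{BISW} B.~Barak, R.~Impagliazzo, A.~Shpilka and A.~Wigderson. Unpublished, 2004.
\bibitem[BY13]{BY} J.~Bourgain and A.~Yehudayoff. Expansion in $\SL_2(\mathbb{R})$ and monotone expanders. \emph{Geom. Funct. Anal.} 23, 2013.
\bibitem[CDG26]{CDG} G.~Cohen, D.~Doron and N.~Goldgraber. Algebraic-geometric Parvaresh--Vardy subspace designs and rank condensers. arXiv:2609.32834, 2026.
\bibitem[CG14]{CG} M.~Cheraghchi and V.~Guruswami. Non-malleable coding against bit-wise and split-state tampering. \emph{TCC}, 2014.
\bibitem[Chu89]{Chung} F.~R.~K.~Chung. Diameters and eigenvalues. \emph{J. Amer. Math. Soc.} 2, 1989.
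\bibitem[Dvi25]{Dvir} Z.~Dvir. Tensor rank and dimension expanders. arXiv:2511.02670, 2025.
\bibitem[DW10]{DW} Z.~Dvir and A.~Wigderson. Monotone expanders: constructions and applications. \emph{Theory of Computing} 6, 2010.
\bibitem[FG14]{FG} M.~A.~Forbes and V.~Guruswami. Dimension expanders via rank condensers. arXiv:1411.7455, 2014.
\bibitem[For02]{Forster} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65, 2002.
\bibitem[GK13]{GK} V.~Guruswami and S.~Kopparty. Explicit subspace designs. \emph{FOCS}, 2013.
\bibitem[GRSZ26]{GRSZ} Z.~Guo, R.~Raj, C.~Shangguan and Z.~Zhang. Explicit rank extractors and subspace designs via function fields, with applications to strong blocking sets. arXiv:2604.13431, 2026.
\bibitem[GRX18]{GRX} V.~Guruswami, N.~Resch and C.~Xing. Lossless dimension expanders via linearized polynomials and subspace designs. \emph{CCC}, 2018.
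\bibitem[Har08]{Harrow} A.~W.~Harrow. Quantum expanders from any classical Cayley graph expander. \emph{Quantum Inf. Comput.} 8, 2008.
\bibitem[Kaz67]{Kazhdan} D.~A.~Kazhdan. Connection of the dual space of a group with the structure of its closed subgroups. \emph{Funct. Anal. Appl.} 1, 1967.
\bibitem[Li23]{Li} X.~Li. Two source extractors for asymptotically optimal entropy, and (many) more. \emph{FOCS}, 2023.
\bibitem[LN97]{LN} R.~Lidl and H.~Niederreiter. \emph{Finite Fields}. Cambridge University Press, second edition, 1997.
\bibitem[LZ08]{LZ} A.~Lubotzky and E.~Zelmanov. Dimension expanders. \emph{J. Algebra} 319, 2008.
\bibitem[MW04]{MW} R.~Meshulam and A.~Wigderson. Expanders in group algebras. \emph{Combinatorica} 24, 2004.
\bibitem[RSW06]{RSW} E.~Rozenman, A.~Shalev and A.~Wigderson. Iterative construction of Cayley expander graphs. \emph{Theory of Computing} 2, 2006.
\bibitem[Wig04]{Wig} A.~Wigderson. Lecture at the Institute for Pure and Applied Mathematics, 2004.
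\end{thebibliography}

\appendix

\section{Existential Arguments}\label{sec:exist}

Here we prove Proposition~\ref{prop:base}, following the method of~\cite{ALW,MW}. Fix $m\in\{2,3\}$ and $\tau\in\{5,7\}$, and let $\Gamma_j\subseteq\SL_3(\Z)$ be the kernel of reduction modulo $\tau^j$. Reduction is surjective onto each $\SL_3(\Z/\tau^j\Z)$. Hence for $j\ge1$ the map $I+\tau^jZ\mapsto Z\bmod\tau$ identifies $\Gamma_j/\Gamma_{j+1}$ with the trace-zero matrices over $\F_\tau$, a group of order $\tau^8$. We take $K=\Gamma_1/\Gamma_h$, with $h$ chosen so that $M\le|K|\le\tau^8M$.

Define the \emph{rank} of $y\in\F_m^K$ to be the dimension of the span of its translates by $K$. We first show that there are few vectors of small rank.

\begin{lemma}\label{lem:count}
At most $2^{17r}$ vectors $y\in\F_m^K$ have rank $r$.
\end{lemma}
\begin{proof}
Consider an $r$-dimensional representation of $K$ over $\F_m$, and let $\tau^i$ be the largest power of $\tau$ that is at most $m^r$. Every element of $\GL_r(\F_m)$ has order less than $m^r$, so all $\tau^i$-th powers in $K$ act trivially. For $j>i$ we have
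\[
(I+\tau^{j-i}Z)^{\tau^i}\equiv I+\tau^jZ\pmod{\tau^{j+1}}\;,
\]
so the subgroup generated by these powers contains the image of $\Gamma_{i+1}$. Thus all $r$-dimensional representations factor through one group of order at most $\tau^{8i}\le m^{8r}$. In particular, there are at most $m^{8r}$ irreducible ones up to isomorphism.

As $m\ne\tau$, every representation is a direct sum of irreducibles. Summing over the compositions of $r$, there are at most $2^rm^{8r}$ representations of dimension $r$.

If $y$ has rank $r$, then $y(g)=\xi(g^{-1}\cdot y)$, where $\xi$ is evaluation at the identity. So $y$ is determined by an $r$-dimensional representation, a vector in it, and a linear functional on it. This leaves at most $(2m^{10})^r\le2^{17r}$ possibilities.
\end{proof}

The next lemma is a standard estimate for codes with a transitive symmetry group.

\begin{lemma}\label{lem:weight}
Let $y\in\F_m^K$ have rank $r$, and let $f\in\F_m^K$ be uniform. The probability that the word $(\langle y,g\cdot f\rangle)_{g\in K}$ has relative weight at most $\frac1{20}$ is at most $2^{-r/2}$.
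\end{lemma}
\begin{proof}
The word is uniform in a linear code of dimension $r$. Replacing $f$ by its translates permutes the coordinates transitively and preserves the code. Consider a word chosen uniformly among the codewords of relative weight at most $\frac1{20}$. By symmetry, each of its coordinates is nonzero with probability at most $\frac1{20}$. Each coordinate therefore has entropy at most $H(\frac1{20})+\frac1{20}<\frac12$ bits, where $H$ is the binary entropy function. Some set of $r$ coordinates determines a codeword, so there are at most $2^{r/2}$ such words among the $m^r\ge2^r$ codewords.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
The group $\Gamma_1$ has finite index in $\SL_3(\Z)$, and so has property $T$~\cite{Kazhdan}. That is, there are a finite set $T_0\subseteq\Gamma_1$ and an $\eps_0>0$ such that, in every unitary representation with no nonzero fixed vector, each unit vector is moved a distance of at least $\eps_0$ by some element of $T_0$. Applying this to the orthogonal complement of the fixed vectors gives $\kappa(K,T_0)\le2/\eps_0$.

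Choose $f_1,\ldots,f_{40}\in\F_m^K$ independently and uniformly. Call a nonzero $y$ \emph{bad} if all forty words $(\langle y,g\cdot f_i\rangle)_g$ have relative weight at most $\frac1{20}$. By Lemmas~\ref{lem:count} and~\ref{lem:weight}, a bad $y$ exists with probability at most $\sum_{r\ge1}2^{17r}2^{-20r}<1$. Fix a choice for which there is none.

Every nontrivial character of $\Z_m^K$ has the form $\chi(f)=\zeta^{\langle y,f\rangle}$, where $y\ne0$ and $\zeta$ is a primitive $m$-th root of unity. Since $|\zeta^a-1|^2\ge3$ for nonzero $a\in\F_m$,
\[
\E_{g\in K,\ 1\le i\le40}|\chi(g\cdot f_i)-1|^2\ge\frac{3}{800}\;.
\]
Lemma~\ref{lem:alw} now bounds $\kappa(\Z_m\wr K,T)$ for $T=T_0\cup\{f_1,\ldots,f_{40}\}$. This bound and the bound on $|T|$ depend only on $\tau$, which takes two values, so they are absolute constants.
\end{proof}

\end{document}
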